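\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\vr}{\varrho}
\newcommand{\vu}{{\bf u}}
\newcommand{\vv}{{\bf v}}
\newcommand{\vw}{{\bf w}}
\newcommand{\vU}{{\bf U}}
\newcommand{\vn}{{\bf n}}
\newcommand{\vG}{{\bf G}}
\newcommand{\bfphi}{\boldsymbol{\varphi}}
\newcommand{\bfpsi}{\boldsymbol{\psi}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bI}{\mathbb{I}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Ov}[1]{\overline{#1}}
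\newcommand{\ep}{\varepsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\D}{\,{\rm d}}
\newcommand{\Cw}{C_{\rm weak}}

\title{Weak solutions to models of compressible\\ non-Newtonian fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider isentropic compressible fluids whose viscous stress is a subgradient of a convex potential with $r$-growth. We prove that global weak solutions exist for all finite energy data and general inflow--outflow conditions on bounded Lipschitz domains in dimension $d=2,3$, provided
\[
r>\frac{3d}{d+2},\qquad \gamma>\max\Big\{1,\frac{d(r-1)}{(d+2)r-3d}\Big\}.
\]
This includes every $\gamma>1$ if $r\ge d$. The solutions carry no defect measure, and the rheological law holds almost everywhere, also in vacuum. For a linear stress with arbitrary anisotropy, $\gamma>d/2$ suffices.
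\end{abstract}

\tableofcontents

\section{Introduction}

The density $\vr$, the velocity $\vu$ and the viscous stress $\bS$ of an isentropic fluid obey
\begin{itemize}
\item {\bf conservation of mass}
\begin{equation}\label{P1}
\partial_t\vr+\Div(\vr\vu)=0;
\end{equation}
\item {\bf balance of linear momentum}
\begin{equation}\label{P2}
\partial_t(\vr\vu)+\Div(\vr\vu\otimes\vu)+\nabla p(\vr)=\Div\bS,\qquad p(\vr)=a\vr^\gamma,\ a>0,\ \gamma>1;
\end{equation}
\item {\bf a rheological law}
\begin{equation}\label{P3}
\bS\in\partial F(\bD\vu),\qquad \bD\vu=\tfrac12(\nabla\vu+\nabla\vu^t),
\end{equation}
where $F$ is a convex potential.
\end{itemize}
The fluid occupies a bounded domain $\Omega\subset R^d$, $d=2,3$, with outer normal $\vn$. We prescribe
\begin{equation}\label{P4}
\vu|_{\partial\Omega}=\vu_B,\quad \vr|_{\Gamma_{\rm in}}=\vr_B,\quad \vr(0)=\vr_0,\quad \vr\vu(0)={\bf m}_0,
\end{equation}
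where $\Gamma_{\rm in}=\{x\in\partial\Omega\mid \vu_B\cdot\vn<0\}$ and $\Gamma_{\rm out}=\partial\Omega\setminus\Gamma_{\rm in}$.

For Newton's law, global weak solutions exist if $\gamma>d/2$, see Lions \cite{Lions}, Feireisl \cite{Fei}, and \cite{CJN} for inflow--outflow data. Recent preprints reach $\gamma>4/3$ on the three-dimensional torus \cite{HPZ} and $\gamma>9/8$ in $R^3$ \cite{LZ}. These results use the effective viscous flux, which is tied to a linear isotropic stress. Bresch and Jabin \cite{BJ} allow a small anisotropy.

For non-linear laws, the multidimensional evolutionary problem has been solved when the pressure is linear (Mamontov \cite{Mam}, Basari\'c \cite{Bas}), or when the law keeps $\Div\vu$ bounded (Feireisl, Liao, and M\'alek \cite{FLM}). Other results concern reduced models: flows without inertia \cite{BB,PS}, one space dimension \cite{BBS}, and steady flows. In the steady case, Burtea and Szlenk \cite{BS} obtained weak solutions for $r>3d/(d+2)$ and $\gamma$ sufficiently large, where $r$ is the growth exponent of $F$.

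For the full problem, Abbatiello, Feireisl, and Novotn\'y \cite[Theorem 3.8]{AFN} constructed \emph{dissipative solutions}. Their momentum equation contains an unknown measure $\mathfrak R$, the Reynolds stress, and \eqref{P3} enters only through an energy inequality. Abbatiello and Feireisl \cite{AF} have recently shown that $\mathfrak R$ can be made diagonal and arbitrarily small. They record the existence of weak solutions for a non-linear stress and $\gamma>1$ as unknown.

We prove that one can take $\mathfrak R=0$ and have \eqref{P3} almost everywhere, under either of the following hypotheses:
\begin{itemize}
\item[{\bf (A)}] $F$ has $r$-growth, $\displaystyle r>\frac{3d}{d+2}$, and $\displaystyle\gamma>\max\Big\{1,\frac{d(r-1)}{(d+2)r-3d}\Big\}$;
\item[{\bf (B)}] $F$ is a quadratic form, not necessarily isotropic, and $\gamma>d/2$.
\end{itemize}
The precise statement is Theorem \ref{MT}. For non-linear $F$ with $r<d$, (A) is smaller than the range in which the convective term is compact. We do not close this gap, see Section \ref{CR}.

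The idea of comparing the limit of the energy balances with the energy balance of the limit, and then taking a $\gamma$-th root, is due to Bresch and Burtea \cite{BB}; see also \cite{BS}. In our setting the second balance is not available, since neither $p(\vr)\Div\vu$ nor $\vr\vu\otimes\vu:\nabla\vu$ is known to be integrable. We deal with this as follows.
\begin{itemize}
\item {\bf Compactness.} In Section \ref{C}, strong convergence of the density and \eqref{P3} are reduced to an inequality between two covariances at almost every time. Only the \emph{oscillation} of the pressure has to belong to $L^{r'}$.
\item {\bf Approximation.} In Section \ref{AP}, we construct approximate solutions with a local energy balance and bound the pressure oscillation. The bound is a relative of the oscillation defect measure of \cite{Fei}, cf.\ \cite{AF,LZ}.
\item {\bf Relative energy.} In Section \ref{RE}, which is the main step, we show that the pressure is locally in $L^{r'}(\Omega)$ at almost every \emph{fixed} time. A relative energy argument on short intervals then gives the covariance inequality.
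\end{itemize}

\section{Weak formulation}

Let $\Omega$ be a bounded Lipschitz domain, $T>0$, and $Q=(0,T)\times\Omega$. We write $\|\cdot\|_q$ for spatial $L^q$ norms, $L^{q_1}L^{q_2}$ for $L^{q_1}(0,T;L^{q_2}(\Omega))$, and $q'$ for the conjugate exponent. The symbol $L^{1+}$ means $L^q(Q)$ for some $q>1$. The pressure potential is $P=p/(\gamma-1)$.

\subsection{Structural restrictions}

We assume that $F:R^{d\times d}_{\rm sym}\to[0,\infty)$ is convex, $F(0)=0$, and
\begin{equation}\label{S1}
\mu\Big|\bD-\frac1d{\rm tr}[\bD]\,\bI\Big|^r-C\le F(\bD)\le C(1+|\bD|^r),\qquad \mu>0,\ r>1.
\end{equation}
Neither differentiability nor strict convexity is required. Thus power-law, Carreau, Bingham and Herschel--Bulkley fluids are included. If $\bS\in\partial F(\bD)$, then $|\bS|\lesssim1+|\bD|^{r-1}$ and $\bS:\bD=F(\bD)+F^*(\bS)\ge F(\bD)$. In case (B) we have $r=2$, and we may assume $d=3$, as $d=2$ falls under (A).

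The data satisfy
\begin{equation}\label{S2}
\begin{gathered}
\vu_B\in C^1_c(R^d;R^d),\qquad \vr_B\in C^1(R^d),\quad \vr_B\ge\underline\vr>0,\\
0\le\vr_0\in L^\gamma(\Omega),\qquad {\bf m}_0=0\ \mbox{on}\ \{\vr_0=0\},\qquad |{\bf m}_0|^2/\vr_0\in L^1(\Omega).
\end{gathered}
\end{equation}
Throughout, $\vv=\vu-\vu_B$.

\subsection{Field equations and energy inequality}

\begin{Definition}[{\bf Weak solution}]\label{WD}
A triple $[\vr,\vu,\bS]$ is a \emph{weak solution} of \eqref{P1}--\eqref{P4} if the following holds.
\begin{itemize}
\item $0\le\vr\in\Cw([0,T];L^\gamma)$, $\vr\vu\in\Cw([0,T];L^{\frac{2\gamma}{\gamma+1}})$, $\vv\in L^r(0,T;W_0^{1,r})$, $\bS\in L^{r'}(Q)$, and the initial values are $\vr_0$, ${\bf m}_0$.
\item $\bS\in\partial F(\bD\vu)$ a.e.\ in $Q$.
\item There is $0\le\vr^\partial\in L^\gamma((0,T)\times\partial\Omega;|\vu_B\cdot\vn|\D S\D t)$, equal to $\vr_B$ on $\Gamma_{\rm in}$, such that
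\begin{align}
\Big[\int_\Omega\vr\varphi\Big]_0^\tau+\int_0^\tau\!\!\int_{\partial\Omega}\vr^\partial\varphi\,\vu_B\cdot\vn&=\int_0^\tau\!\!\int_\Omega\vr(\partial_t\varphi+\vu\cdot\nabla\varphi),\label{W1}\\
\Big[\int_\Omega\vr\vu\cdot\bfphi\Big]_0^\tau&=\int_0^\tau\!\!\int_\Omega\vr\vu\cdot\partial_t\bfphi+(\vr\vu\otimes\vu+p(\vr)\bI-\bS):\nabla\bfphi\label{W2}
\end{align}
for all $\tau\in[0,T]$ and all $\varphi,\bfphi\in C^1(\Ov Q)$ with $\bfphi|_{\partial\Omega}=0$.
\item For a.a.\ $\tau$,
\begin{multline}\label{W3}
\Big[\int_\Omega\tfrac12\vr|\vv|^2+P(\vr)\Big]_0^\tau+\int_0^\tau\!\!\int_\Omega\bS:\bD\vu+\int_0^\tau\!\!\int_{\partial\Omega}P(\vr^\partial)\vu_B\cdot\vn\\
\le\int_0^\tau\!\!\int_\Omega(\bS-p(\vr)\bI):\nabla\vu_B-\vr(\vu\cdot\nabla\vu_B)\cdot\vv.
\end{multline}
\end{itemize}
\end{Definition}

\subsection{Exponents and truncations}

Put $\kappa_0=\frac12(1-\frac1\gamma)$. Hypotheses (A), (B) allow us to fix $m\in(r,\infty)$ and $\kappa$ with
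\begin{equation}\label{X1}
\frac1m>\frac1r-\frac1d,\qquad 0<\kappa<\kappa_0,\qquad
\begin{cases}\kappa=r'/m&\mbox{in case (A)},\\ \frac1\gamma+\frac2m+\kappa\le1&\mbox{in case (B)}.\end{cases}
\end{equation}
In both cases $\frac1\gamma+\frac2m<1$, and $W^{1,r}(\Omega)$ embeds compactly in $L^{\tilde m}(\Omega)$ for some $\tilde m>m$.

Let $\theta=\gamma\kappa$, so that $2\theta<\gamma-1$. Fix $\beta>1$ so large that $\bar\beta=\beta+\gamma-1$ and $s=\bar\beta/\theta$ satisfy
\begin{equation}\label{X2}
\frac\gamma{\bar\beta}+\frac3s<\min\Big\{\frac1r,\frac1{r'}\Big\}.\qquad\mbox{Note that also}\quad \frac\beta{\bar\beta}+\frac2s<1.
\end{equation}
Finally, $T_k(z)=k\mathcal T(z/k)$, where $\mathcal T$ is smooth, concave and non-decreasing on $[0,\infty)$, $\mathcal T(z)=z$ for $z\le1$, and $\mathcal T$ is constant for $z\ge3$.

\section{Compactness}\label{C}

\subsection{Sequences and their Young measures}

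We call $b\in C^1[0,\infty)$ \emph{admissible} if $b'$ is constant for large arguments. Our approximate densities satisfy a damped, renormalized equation of continuity:
\begin{multline}\label{C1}
\Big[\int_\Omega b(\vr)\varphi\Big]_0^\tau+\int_0^\tau\!\!\int_{\partial\Omega}\nu[b]\,\varphi\,\vu_B\cdot\vn\\
=\int_0^\tau\!\!\int_\Omega b(\vr)(\partial_t\varphi+\vu\cdot\nabla\varphi)-\Big((\vr b'(\vr)-b(\vr))\Div\vu+\delta\vr^\beta b'(\vr)\Big)\varphi
\end{multline}
for all admissible $b$ and $\varphi\in C^1(\Ov Q)$. Here $\nu=\nu_{t,x}$ is a family of probability measures on $[0,\infty)$, equal to the Dirac mass at $\vr_B$ on $\Gamma_{\rm in}$, and $\nu[b]=\int b\D\nu$.

In this section we consider a sequence with the following properties.
\begin{itemize}
\item[(H1)] $\vr_n^\gamma+\vr_n|\vu_n|^2$ is bounded in $L^\infty L^1\cap L^{1+}$, $\vv_n$ is bounded in $L^r(0,T;W_0^{1,r})$, and $\vr_n\vu_n$ converges in $\Cw([0,T];L^{2\gamma/(\gamma+1)})$.
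\item[(H2)] \eqref{C1} holds with $\delta_n\to\delta\ge0$, and $\vr_n(0)$ converges in $L^\gamma$. The functions $\delta_n\vr_n^{\bar\beta}$ and $\nu_n[P]|\vu_B\cdot\vn|$ are bounded in $L^1$.
\item[(H3)] $\bS_n\in\partial F_n(\bD\vu_n)$, where $F_n\ge0$ are convex, satisfy \eqref{S1} uniformly, and converge to $F$ locally uniformly.
\end{itemize}
We pass to subsequences without comment. Then $(\vr_n,\vu_n,\nabla\vu_n,\bS_n)$ generates a Young measure. We denote its variables by $(\hat\vr,\hat\vu,\nabla\hat\vu,\hat\bS)$, and its mean, covariance and variance by $\av\cdot$, $\cov$, $\var$. Inside these, functions of the density are evaluated at $\hat\vr$. We put
\[
\vr=\av{\hat\vr},\quad \vu=\av{\hat\vu},\quad \bS=\av{\hat\bS},\quad \hat p=p(\hat\vr),\quad \bar p=\av{\hat p}.
\]
By \eqref{C1}, $b(\vr_n)\to\av b$ in $\Cw([0,T];L^\gamma)$ for admissible $b$.

Lemma \ref{AL} gives $\vr_n\vu_n\rightharpoonup\vr\vu$ and $\vr_n\vu_n\otimes\vu_n\rightharpoonup\vr\vu\otimes\vu$. Applied to $\vr_n$ and $\min\{|\vu_n|^2,k\}$, it gives $\vr\av{\min\{|\hat\vu|^2,k\}}\le\vr|\vu|^2$ for every $k$. Hence $\hat\vu=\vu$ almost surely where $\vr>0$. As $\hat\vr=0$ where $\vr=0$, we get
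\begin{equation}\label{C2}
\hat\vr(\hat\vu-\vu)=0\ \mbox{almost surely},\qquad \vr_n|\vu_n-\vu|\to0\ \mbox{in}\ L^1(Q).
\end{equation}
The limit of \eqref{C1} is therefore
\begin{equation}\label{C3}
\partial_t\av b+\Div(\av b\vu)+\av{(\hat\vr b'-b)\Div\hat\vu}+\delta\av{\hat\vr^\beta b'}=0,
\end{equation}
with initial and boundary terms as in \eqref{C1}, where $\nu$ is the weak limit of $\nu_n$.

We shall use the condition
\begin{equation}\label{OSC}
\av{|\hat p-\bar p|^{r'}}\in L^1(Q).
\end{equation}
Under \eqref{OSC}, both of the following \emph{defects} are in $L^1(Q)$:
\[
\cC=\av{(\hat p-\bar p)(\Div\hat\vu-\Div\vu)},\qquad \cD=\av{\hat\bS:\bD\hat\vu}-\bS:\bD\vu.
\]
Since $\hat\bS\in\partial F(\bD\hat\vu)$, the inequalities of Jensen and Fenchel--Young give
\begin{equation}\label{C4}
\cD\ge F(\bD\vu)+F^*(\bS)-\bS:\bD\vu\ge0.
\end{equation}
In particular, $\cD=0$ implies \eqref{P3}.

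\subsection{Strong convergence of the density}

\begin{Proposition}[{\bf Density}]\label{CP1}
Assume {\rm (H1)--(H3)}, \eqref{OSC}, and $\cC\ge0$ a.e. Then $\vr_n\to\vr$ in $L^\gamma(Q)$.
\end{Proposition}

\begin{proof}
For $k\ge1$ and $\eta>0$ set
\[
y=T_k(\hat\vr),\quad \tilde y=\hat\vr T_k'(\hat\vr)\in[0,y],\quad z=(\eta+\av{y^\gamma})^{1/\gamma},\quad Y=z-\av y\ge0.
\]
The function $\av{y^\gamma}$ is bounded and solves \eqref{C3} with an integrable source, so it can be renormalized \cite{DL}. We obtain $\partial_tY+\Div(Y\vu)=f$ in $\mathcal D'(Q)$, where
\begin{align*}
f={}&\frac{z^{1-\gamma}}\gamma\cov(y^\gamma-\gamma y^{\gamma-1}\tilde y,\Div\hat\vu)-\cov(y-\tilde y,\Div\hat\vu)\\
&+\av{z-y+\tilde y(1-(y/z)^{\gamma-1})}\Div\vu+\delta\av{\hat\vr^\beta T_k'(\hat\vr)(1-(y/z)^{\gamma-1})}.
\end{align*}

{\bf Step 1: Integration over $\Omega$.} Let $\varphi_h=\min\{1,{\rm dist}(x,\partial\Omega)/h\}$ and $\mu_h=\vu_B\cdot\nabla\varphi_h$. By Hardy's inequality, $\vu\cdot\nabla\varphi_h-\mu_h\to0$ in $L^1(Q)$ as $h\to0$. For a Lipschitz domain, $\int|\nabla\varphi_h|\to|\partial\Omega|$. Reshetnyak's continuity theorem \cite[Theorem 2.39]{AFP} then gives $\mu_h^\pm\D x\to(\vu_B\cdot\vn)^\mp\D S$ as measures, where $x^\pm=\max\{\pm x,0\}$.

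Let $b$ be bounded and admissible. Testing \eqref{C3} with $\varphi(1-\varphi_h)$ shows that $\av b\mu_h\to-\nu[b]\,\vu_B\cdot\vn\D S\D t$. The limits of $\av b\mu_h^\pm$ are absolutely continuous with respect to the mutually singular measures $(\vu_B\cdot\vn)^\mp\D S\D t$. Hence
\[
\av b\mu_h^+\to b(\vr_B)(\vu_B\cdot\vn)^-\D S\D t.
\]
Now $Y$ is a concave function of $(\av{y^\gamma},\av y)$. We bound it by its tangent plane at $(T_k(\vr_B)^\gamma,T_k(\vr_B))$, where its value is at most $\eta^{1/\gamma}$. This gives $\limsup_h\int_0^\tau\!\int_\Omega Y\mu_h\lesssim\eta^{1/\gamma}$. Concavity and weak continuity in time similarly give $\limsup_{t\to0}\int_\Omega Y(t)\le\eta^{1/\gamma}|\Omega|$. Thus, for a.a.\ $\tau$,
\begin{equation}\label{C5}
\int_\Omega Y(\tau)\le C\eta^{1/\gamma}+\int_0^\tau\!\!\int_\Omega f,
\end{equation}
with $C$ independent of $k$ and $\eta$.

{\bf Step 2: The limits $k\to\infty$ and $\eta\to0$.} The quantities $y^\gamma$, $y^{\gamma-1}\tilde y$ and $y-\tilde y$ are Lipschitz functions of $\hat p$, uniformly in $k$. The Lipschitz constant of the last one is $O(k^{1-\gamma})$. So both covariances in $f$ are dominated by a multiple of $\av{|\hat p-\bar p||\Div\hat\vu-\Div\vu|}\in L^1(Q)$, and the second tends to zero.

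Both $z^{\gamma-1}|z-y|$ and $y|z^{\gamma-1}-y^{\gamma-1}|$ are at most $|z^\gamma-y^\gamma|$. The coefficient of $\Div\vu$ is therefore dominated by $C_\eta(1+\av{|\hat p-\bar p|})\in L^{r'}(Q)$. If $\delta>0$, the last term is dominated by $C_\eta\av{1+\hat\vr^{\bar\beta}}$. Consequently, with $z$ now denoting $(\eta+\av{\hat\vr^\gamma})^{1/\gamma}$,
\[
f\to-\frac{\gamma-1}{a\gamma}z^{1-\gamma}\cC+\eta z^{1-\gamma}\Div\vu+\delta\big(\av{\hat\vr^\beta}-z^{1-\gamma}\av{\hat\vr^{\bar\beta}}\big)\quad\mbox{in}\ L^1(Q).
\]
The first term is non-positive, and $\eta z^{1-\gamma}\le\eta^{1/\gamma}$. H\"older's inequality gives $\av{\hat\vr^\beta}\av{\hat\vr^\gamma}^{1-1/\gamma}\le\av{\hat\vr^{\bar\beta}}$, so the positive part of the last term tends to zero in $L^1$ as $\eta\to0$.

Thus \eqref{C5} yields $\av{\hat\vr^\gamma}^{1/\gamma}=\av{\hat\vr}$, that is, $\hat\vr=\vr$. As $\vr_n^\gamma$ is equi-integrable, the claim follows.
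\end{proof}

\subsection{Identification of the viscous stress}

In vacuum, $\vu_n$ may oscillate in time, so $\bS_n\vu_n$ need not converge to $\bS\vu$. Let $\ff$ be the weak-$*$ limit of $|\bS_n||\vu_n-\vu|$ in the measures on $\Ov Q$. By Lebesgue's differentiation theorem, the measure
\[
\ff_t=\lim_{\tau\to0+}\tau^{-1}\ff((t,t+\tau)\times\cdot\,)
\]
exists as a weak-$*$ limit on $\Ov\Omega$ for a.a.\ $t$.

\begin{Proposition}[{\bf Stress}]\label{CP2}
Assume {\rm (H1)--(H3)} and \eqref{OSC}, and let $0\le\cD_0\in L^1(Q)$. Suppose that for a.a.\ $t$,
\begin{equation}\label{STAR}
\int_\Omega\varphi\,(\cD+\cD_0-\cC)(t)\D x\le\int_\Omega|\nabla\varphi|\D\ff_t\qquad\mbox{for all}\ 0\le\varphi\in C_c^\infty(\Omega).
\end{equation}
Then $\vr_n\to\vr$ in $L^\gamma(Q)$ and $\cD=\cD_0=0$. In particular, \eqref{P3} holds.
\end{Proposition}

\begin{proof}
We first show that for a.a.\ $t_0$,
\begin{equation}\label{C6}
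\ff_{t_0}\le gh\D x,\qquad\mbox{where}\quad g\in W_0^{1,r}(\Omega),\quad h\in L^{r'}(\Omega),\quad \vr(t_0)g=0.
\end{equation}
The functions $M_n(t)=\int_\Omega\vr_n|\vu_n-\vu|$ tend to zero in $L^1(0,T)$, and $M_n\lesssim1+\|\vu(t)\|_{\gamma'}$. So $M_n\to0$ in $L^r(0,T)$.

Let $t_0$ be a point where $\ff_{t_0}$ exists, and where the limit measure of $\|\vu_n-\vu\|_{W^{1,r}}^r+\|\bS_n\|_{r'}^{r'}$ on $[0,T]$ has a finite derivative. Choose $I_j=(t_0,t_0+\tau_j)$ with $\tau_j\to0$, and then $n_j\to\infty$, so that the following holds for averages over $I_j$:
\begin{itemize}
\item those of $\|\vu_{n_j}-\vu\|_{W^{1,r}}^r+\|\bS_{n_j}\|_{r'}^{r'}$ are bounded;
\item those of $M_{n_j}^r$ tend to zero;
\item those of $|\bS_{n_j}||\vu_{n_j}-\vu|$ tend to $\ff_{t_0}$.
\end{itemize}
The functions
\[
g_j=\Big(\frac1{\tau_j}\int_{I_j}|\vu_{n_j}-\vu|^r\D t\Big)^{1/r},\qquad h_j=\Big(\frac1{\tau_j}\int_{I_j}|\bS_{n_j}|^{r'}\D t\Big)^{1/r'}
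\]
are bounded in $W_0^{1,r}(\Omega)$ and $L^{r'}(\Omega)$, respectively. So $g_j\to g$ in $L^r$, $h_j\rightharpoonup h$ in $L^{r'}$, and $\ff_{t_0}\le gh\D x$. For $t\in I_j$,
\[
\int_\Omega\vr(t_0)|\vu_{n_j}-\vu|(t)\le M_{n_j}(t)+\|\vr_{n_j}(t)-\vr(t_0)\|_{W^{-1,r'}}\|(\vu_{n_j}-\vu)(t)\|_{W^{1,r}}.
\]
The $W^{-1,r'}$ norm tends to zero uniformly on $I_j$, because $L^\gamma$ embeds compactly in $W^{-1,r'}$. Interpolation between $L^1$ and $L^m$ now gives $\min\{\vr(t_0),1\}g_j\to0$ in $L^r$. This proves \eqref{C6}.

At a.a.\ $x_0\in\{g=0\}$ we have $\nabla g(x_0)=0$. By the $L^r$-differentiability of Sobolev functions \cite[Section 6.1]{EG}, the mean of $g^r$ over the ball $B_R(x_0)$ is $o(R^r)$. Take a standard cut-off function of $B_R(x_0)$ in \eqref{STAR}, divide by $R^d$, and let $R\to0$. We get $\cD+\cD_0\le\cC$ a.e.\ in $\{\vr>0\}$. Since $\cC=0$ in $\{\vr=0\}$, we have $\cC\ge0$ a.e.\ in $Q$. Proposition \ref{CP1} gives strong convergence of the density, and so $\cC=0$.

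Finally, let $\varphi\to1$ in \eqref{STAR} along cut-off functions whose gradients are supported in shrinking boundary strips and bounded by $C/{\rm dist}(x,\partial\Omega)$. By Hardy's inequality, $\int gh|\nabla\varphi|\to0$. Hence $\cD=\cD_0=0$.
\end{proof}

\section{Approximate solutions}\label{AP}

For $\delta\in(0,1]$ and $\ep\ge0$ we couple \eqref{C1} with
\begin{equation}\label{E1}
\partial_t(\vr\vv)+\Div(\vr\vv\otimes\vu)+\vr\vu\cdot\nabla\vu_B+\delta\vr^\beta\vv+\delta|\vv|^{s-2}\vv+\ep\mathcal L\vv+\nabla p(\vr)=\Div\bS,
\end{equation}
where $(\mathcal L\vv,\bfphi)=\int_\Omega\nabla^3\vv:\nabla^3\bfphi$ on $H_0^3(\Omega)$. The associated energy inequality is
\begin{multline}\label{E2}
\Big[\int_\Omega\tfrac12\vr|\vv|^2+P(\vr)\Big]_0^\tau+\int_0^\tau\!\!\int_\Omega\Big(\bS:\bD\vu+\delta|\vv|^s+\delta\vr^\beta P'(\vr)+\ep|\nabla^3\vv|^2\Big)\\
+\int_0^\tau\!\!\int_{\partial\Omega}\nu[P]\,\vu_B\cdot\vn\le\int_0^\tau\!\!\int_\Omega(\bS-p(\vr)\bI):\nabla\vu_B-\vr(\vu\cdot\nabla\vu_B)\cdot\vv.
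\end{multline}
We take initial data $0<\vr_{0,\delta}\in C^1(\Ov\Omega)$ and $\vv_{0,\delta}\in C_c^\infty(\Omega)$ such that, as $\delta\to0$,
\[
\vr_{0,\delta}\to\vr_0\ \mbox{in}\ L^\gamma,\qquad \sqrt{\vr_{0,\delta}}\,(\vv_{0,\delta}+\vu_B)\to{\bf m}_0/\sqrt{\vr_0}\ \mbox{in}\ L^2.
\]
We use \eqref{S1}, Gronwall's lemma, and the trace-free Korn inequality $\|\nabla\vv\|_r\lesssim\|\bD\vv-\frac1d\Div\vv\,\bI\|_r$ on $W_0^{1,r}$ \cite{BCD}. Then \eqref{E2} bounds
\begin{equation}\label{E3}
\sup_t\int_\Omega\big(\vr^\gamma+\vr|\vu|^2\big)+\int_Q\Big(|\nabla\vu|^r+|\bS|^{r'}+\delta\vr^{\bar\beta}+\delta|\vv|^s+\ep|\nabla^3\vv|^2\Big)+\int_0^T\!\!\int_{\partial\Omega}\nu[P]|\vu_B\cdot\vn|
\end{equation}
independently of all approximation parameters.

\subsection{First level approximation}

Fix $\ep,\delta>0$. Let $X_n\subset C_c^\infty(\Omega;R^d)$ be increasing finite-dimensional spaces that contain $\vv_{0,\delta}$ and whose union is dense in $H_0^3$. Let $F_n$ be mollifications of $F$.

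Given $\vv\in C([0,T];X_n)$, we solve \eqref{C1} by characteristics. The field $\vu=\vv+\vu_B$ has a $C^1$ flow in $R^d$. Apply the area formula to the map that sends a point of $(0,T)\times\partial\Omega$ to the initial position of the trajectory through it. It shows that almost every trajectory meets the boundary finitely many times, and only at points where $\vn$ exists and $\vu_B\cdot\vn\ne0$. On each passage through $\Omega$ we solve
\[
\dot\vr=-\vr\Div\vu-\delta\vr^\beta,
\]
starting from $\vr_{0,\delta}$ or $\vr_B$. Integration along trajectories and the area formula give \eqref{C1} for all $b\in C^1$, with Dirac measures $\nu$. The density lies between positive constants determined by $\int_0^T\|\Div\vu\|_\infty$. Transversal crossings are stable, so $\vr$ depends continuously on $\vv$ with respect to a.e.\ convergence.

We impose \eqref{E1} on test functions from $X_n$, with $\bS=\partial F_n(\bD\vu)$. By \eqref{C1}, this is a system of ordinary differential equations for $\vv$ with a positive definite mass matrix. Schauder's theorem gives a local solution. Testing with $\vv$ and taking $b=P$ in \eqref{C1} gives \eqref{E2}. The bound \eqref{E3} controls $\int\|\Div\vu\|_\infty\D t$, hence $\vr$, $1/\vr$ and $\vv$. So the solution extends to $[0,T]$.

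\subsection{Second and third level approximations}

We let first $n\to\infty$ and then $\ep\to0$, keeping $\delta$ fixed. By \eqref{X2} and \eqref{E3}, $p(\vr)$ and $\vr|\vu|^2$ are bounded in $L^q(Q)$ for some $q>r'$, and $\vr^\beta|\vu|^2$ and $\vr|\vu|^3$ are bounded in $L^{1+}$. In both limits (H1)--(H3) and \eqref{OSC} hold. By \eqref{C2}, the limit solves \eqref{E1} with $p(\vr)$, $\vr^\beta$, $|\vv|^{s-2}\vv$ replaced by their Young measure means.

This limit satisfies the balance of kinetic energy
\begin{multline}\label{E4}
\frac{\rm d}{{\rm d}t}\int_\Omega\tfrac12\varphi\vr|\vv|^2=\int_\Omega\tfrac12\vr|\vv|^2\vu\cdot\nabla\varphi-(\bS-\bar p\,\bI):\nabla(\varphi\vv)\\
-\int_\Omega\varphi\Big(\vr(\vu\cdot\nabla\vu_B)+\tfrac\delta2\av{\hat\vr^\beta}\vv+\delta\av{|\hat\vv|^{s-2}\hat\vv}\Big)\cdot\vv-\ep(\mathcal L\vv,\varphi\vv)
\end{multline}
for $0\le\varphi\in C^\infty(\Ov\Omega)$. Indeed, the increment of $\int\frac12\varphi\vr|\vv|^2$ over $(t,t+h)$ lies between the values of
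\[
\int_\Omega\varphi\Big([\vr\vv]_t^{t+h}\cdot{\bf V}-\tfrac12[\vr]_t^{t+h}|{\bf V}|^2\Big)
\]
at ${\bf V}=\vv(t)$ and at ${\bf V}=\vv(t+h)$. We express these values by the equations, divide by $h$, integrate against a non-negative test function of $t$, and let $h\to0$. All time averages converge by \eqref{X2}, and both bounds tend to the right-hand side of \eqref{E4}.

Put $\cD_0=\delta\av{|\hat\vv|^{s-2}\hat\vv\cdot(\hat\vv-\vv)}\ge0$. It vanishes only if $\hat\vv=\vv$.

\medskip
{\bf The limit $n\to\infty$.} The Galerkin solutions satisfy the analogue of \eqref{E4} with $\varphi=1$. Pass to the limit in it, using lower semicontinuity in the dissipative terms, and subtract \eqref{E4}. This gives
\[
\int_\Omega(\cD+\cD_0-\cC)\le0\quad\mbox{for a.a.}\ t.
\]
Lemma \ref{AL} applies to $b(\vr_n)$ and $\Div\vv_n$, the latter being bounded in $L^2(0,T;H^2)$. Hence $\cC=0$, and so $\cD=\cD_0=0$. Together with Proposition \ref{CP1}, this shows that the limit solves \eqref{C1}, \eqref{E1} and \eqref{P3}. It satisfies \eqref{E2} by lower semicontinuity, and \eqref{E4} for all $\varphi$.

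\medskip
{\bf The limit $\ep\to0$.} For $\varphi\ge0$, interpolation gives
\[
\ep(\mathcal L\vv,\varphi\vv)\ge-C\ep\|\vv\|_{H^3}^{5/3}\|\vv\|_2^{1/3},
\]
and the time integral of the right-hand side is $O(\ep^{1/6})$. Pass to the limit in \eqref{E4} with $\varphi\in C_c^\infty(\Omega)$, and subtract \eqref{E4} for the limit. Among the flux terms only $\bS\vv$ leaves an error, and this error is bounded by $\ff$. We obtain \eqref{STAR}, and Proposition \ref{CP2} identifies all non-linear terms.

For $\ep=0$, equation \eqref{E1} reads
\begin{equation}\label{E5}
\partial_t(\vr\vu)+\Div(\vr\vu\otimes\vu)+\delta\vr^\beta\vu+\delta|\vv|^{s-2}\vv+\nabla p(\vr)=\Div\bS.
\end{equation}
Repeat the proof of \eqref{E4} with $\vu$ in place of $\vv$ and $\varphi\in C_c^\infty(\Omega)$. Then add \eqref{C1} with $b=P$, which is allowed as $\vr\in L^{\bar\beta}(Q)$. We have proved the following.

\begin{Proposition}[{\bf Approximate solutions, level III}]\label{EP1}
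For each $\delta\in(0,1]$ there is a solution of \eqref{C1}, \eqref{E5}, \eqref{P3} that satisfies \eqref{E2} with $\ep=0$. With $E=\frac12\vr|\vu|^2+P(\vr)$, it also satisfies
\begin{equation}\label{E6}
\partial_tE+\Div\big((E+p(\vr))\vu-\bS\vu\big)+\bS:\bD\vu\le\delta|\vv|^{s-1}|\vu_B|\quad\mbox{in}\ \mathcal D'(Q).
\end{equation}
\end{Proposition}

\subsection{Pressure estimates}

Let $e=1+p(\vr)+\vr|\vu|^2$. Then $e$ is bounded in $L^\infty L^1$, and
\begin{equation}\label{E7}
\vr|\vu|\lesssim e^{1-\kappa_0}\le e^{1-\kappa}.
\end{equation}

We use the Bogovskii operator $\mathcal B$ of the Lipschitz domain $\Omega$, see \cite{GHH}. It satisfies $\Div\mathcal B[g]=g-\frac1{|\Omega|}\int g$. For $1<q<\infty$ it maps $L^q$ into $W_0^{1,q}$, and $(W^{1,q'})^*$ into $L^q$. Thus its adjoint $\mathcal B^*$ maps $L^q$ into $W^{1,q}$.

Let $b=T_k((1+\vr)^\theta)$, so that $b+\vr|b'|\lesssim e^\kappa$ uniformly in $k$. Put $\bfpsi=\mathcal B[b]$ and $\Phi=\mathcal B^*[\vr\vu]$. For fixed $k$ and $\delta$ we have $\partial_t\bfpsi\in L^r(Q)$ and $\vr\vu\in L^{r'}(Q)$, so $\bfpsi$ is a test function in \eqref{E5}. Using \eqref{C1} we get
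\begin{align*}
\int_Qp\,b={}&\frac1{|\Omega|}\int_0^T\Big(\int_\Omega p\int_\Omega b\Big)+\Big[\int_\Omega\vr\vu\cdot\bfpsi\Big]_0^T+\int_0^T\!\!\int_{\partial\Omega}\nu[b]\Phi\,\vu_B\cdot\vn\\
&+\delta\int_Q\Big((\vr^\beta\vu+|\vv|^{s-2}\vv)\cdot\bfpsi+\vr^\beta b'\Phi\Big)\\
&+\int_Q\Big(\bS:\nabla\bfpsi-\vr\vu\otimes\vu:\nabla\bfpsi-b\,\vu\cdot\nabla\Phi+(\vr b'-b)\Phi\Div\vu\Big).
\end{align*}
The first line is bounded. Indeed, $b$ is bounded in $L^\infty L^{1/\kappa}$, $\nu[b]$ is bounded in $L^{1/\kappa}(|\vu_B\cdot\vn|\D S\D t)$, and $\vr\vu$ and the trace of $\Phi$ are bounded in $L^{1/(1-\kappa)}$ uniformly in time.

For the second line, the norms in $Q$ satisfy
\[
\|1+\vr\|_{L^{\bar\beta}}\lesssim\delta^{-1/\bar\beta},\qquad \|\vu\|_{L^s}+\|\bfpsi\|_{L^s}\lesssim\delta^{-\theta/\bar\beta},\qquad \|\Phi\|_{L^{\bar\beta/(1+\theta)}}\lesssim\delta^{-(1+\theta)/\bar\beta}.
\]
As $\beta+2\theta<\bar\beta$, this line is bounded as well. It remains to estimate the third line.

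\medskip
{\bf Case (B).} By \eqref{X1} and the inequalities of H\"older and Sobolev, the third line is at most a constant times
\[
\int_0^T\|b\|_{1/\kappa}\big(\|\bS\|_2+\|\vr\|_\gamma\|\vu\|_{W^{1,2}}^2\big)\D t\lesssim1.
\]
Letting $k\to\infty$, we bound $p(\vr)$ in $L^{1+\kappa}(Q)$. Moreover, $\vr|\vu|^2$ is bounded in $L^1L^q$, and $\vr\vu$ in $L^2L^{q_1}$, for some $q>1$ and $q_1>m'$. These bounds can be interpolated with \eqref{E3}.

\medskip
{\bf Case (A).} The number $Z=\int_Qe^{1+\kappa}\ge|Q|$ is finite, since $1+\kappa\le r'$. By interpolation with $L^\infty L^1$,
\begin{equation}\label{E8}
\|e\|_{L^{1/t}L^{1/(1-\kappa t)}}\lesssim Z^t\quad\mbox{for}\ 0<t\le\frac1{1+\kappa};\qquad\mbox{in particular,}\quad\|e\|_{L^{r'}L^{m'}}\lesssim Z^{1/r'}.
\end{equation}
By \eqref{E7},
\[
\int_Q\Big(\vr|\vu|^2|\nabla\bfpsi|+b|\vu||\nabla\Phi|+\vr|\vu|^2e^\kappa\Big)\lesssim\int_0^T\|e\|_{m'}\|\vu\|_m\D t\lesssim Z^{1/r'}.
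\]
Since $\kappa<\frac12<r-1$, we can define $q\in(1,\infty)$ by $\frac1q=\frac1{r'}-\frac\kappa{1+\kappa}$. Since $\kappa r\le1+\kappa$,
\[
\int_Q|\bS||\nabla\bfpsi|\lesssim Z^{\kappa/(1+\kappa)}\lesssim Z^{1/r'}.
\]
Next, \eqref{E7} and \eqref{E8} with $(1-\kappa)t=1/q$ give $\|\vr\vu\|_{L^qL^{q_1}}\lesssim Z^{1/q}$, where $\frac1{q_1}=1-\kappa-\frac\kappa q$. The Sobolev condition $\frac1{q_1}-\frac1d\le\frac1q$ is equivalent to $\frac1r-\frac1d\le\frac1m$. Hence $\|\Phi\|_{L^q(Q)}\lesssim Z^{1/q}$, and
\[
\int_Qe^\kappa|\Phi||\Div\vu|\lesssim Z^{\kappa/(1+\kappa)+1/q}=Z^{1/r'}.
\]
Letting $k\to\infty$ we obtain
\[
Z\lesssim1+\int_Q\big(p^{1+\kappa}+\vr|\vu|^2e^\kappa\big)\lesssim Z^{1/r'},
\]
so $Z$ is bounded. Finally, take $t$ slightly below $1/r'$ in \eqref{E8}, and use the bound on $\vu$ in $L^rL^{\tilde m}$. This bounds $e|\vu|$ in $L^{1+}$.

We summarize.

\begin{Lemma}[{\bf Higher integrability}]\label{EL1}
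Uniformly in $\delta$, the function $e$ is bounded in $L^{1+}$, and $\vr\vu$ is bounded in $L^qL^{m'}$ for some $q>r'$. In case {\rm (A)}, $e$ is bounded in $L^{1+\kappa}(Q)\cap L^{r'}L^{m'}$, and $e|\vu|$ is bounded in $L^{1+}$.
\end{Lemma}

\subsection{Oscillations of the pressure}\label{OP}

From now on, $(\vr_n,\vu_n,\bS_n)$ are the solutions from Proposition \ref{EP1} with $\delta_n\to0$. By \eqref{X2} and \eqref{E3}, the terms $\delta_n\vr_n^\beta(1+|\vu_n|)$ and $\delta_n|\vv_n|^{s-1}$ tend to zero in $L^{1+}$. So (H1)--(H3) hold, and the limit satisfies \eqref{C3} with $\delta=0$ and
\begin{equation}\label{E9}
\partial_t(\vr\vu)+\Div(\vr\vu\otimes\vu)+\nabla\bar p=\Div\bS.
\end{equation}

We use the commutator argument of Lions \cite{Lions}. Let $\cA$ be a Fourier multiplier from scalars to vectors, with a symbol that is smooth off the origin and homogeneous of degree $-1$. Let $\chi\in C_c^\infty(Q)$, let $b$ be bounded and admissible with $b(0)=0$, and put $f_n=\chi(b(\vr_n)-\av b)$. We claim that
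\begin{equation}\label{E10}
\int_Q\chi\,(\bS_n-p(\vr_n)\bI):\nabla\cA f_n\to0.
\end{equation}
Test \eqref{E5} with $\chi\cA f_n$. As $f_n\to0$ in $\Cw([0,T];L^q)$ for every finite $q$, we have $\cA f_n\to0$ uniformly on $Q$. Thus the damping terms and the terms with derivatives of $\chi$ disappear. It remains to pair $\chi\vr_n\vu_n$ with
\[
(\partial_t+\vu_n\cdot\nabla)\cA f_n=\cA g_n-\cA\Div\big(\chi b(\vr_n)(\vu_n-\vu)\big)+(\vu_n-\vu)\cdot\nabla\cA f_n+\sum_j[u_j,\partial_j\cA]f_n,
\]
where $g_n\rightharpoonup0$ in $L^r(Q)$ by \eqref{C1} and \eqref{C3}. Let $q>r'$ be as in Lemma \ref{EL1}. Each of the four pairings tends to zero:
\begin{itemize}
\item $\cA^*(\chi\vr_n\vu_n)$ converges in measure and is bounded in $L^q(0,T;W^{1,m'})$. By \eqref{X1} it converges in $L^{r'}(Q)$.
\item $b(\vr_n)(\vu_n-\vu)$ tends to zero in measure by \eqref{C2} and is bounded in $L^rL^{\tilde m}$. So it tends to zero in $L^{q'}L^m$.
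\item Similarly, $\vr_n\vu_n\otimes(\vu_n-\vu)\to0$ in $L^{1+}$, while $\nabla\cA f_n$ is bounded in every Lebesgue space with finite exponent.
\item For a.a.\ $t$ the commutator tends to zero in $L^m(\Omega)$. To see this, approximate $\vu(t)$ in $L^{\tilde m}$ by smooth functions, for which it is compact. Its norm is at most $C\|\vu(t)\|_{\tilde m}$, so it tends to zero in $L^{q'}L^m$.
\end{itemize}
This proves \eqref{E10}.

Take $\cA=\nabla\Delta^{-1}$. The sequence $\sigma_n=\Delta^{-1}\Div\Div(1_\Omega\bS_n)$ is bounded in $L^{r'}((0,T)\times R^d)$. We include it in the Young measure and write $\sigma=\av{\hat\sigma}$. As $[\chi,\nabla^2\Delta^{-1}]f_n\to0$ in $L^r(Q)$, relation \eqref{E10} says that
\[
\av{(\hat p-\bar p)b}=\av{(\hat\sigma-\sigma)b}\quad\mbox{a.e.\ in}\ Q.
\]
Using a countable dense family, we see that at a.a.\ points this holds for all bounded Borel functions $b$. The choice $b={\rm sgn}(\hat p-\bar p)\min\{|\hat p-\bar p|,k\}^{r'-1}$, H\"older's inequality and the limit $k\to\infty$ give the following.

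\begin{Lemma}[{\bf Oscillations}]\label{EL2}
We have $\av{|\hat p-\bar p|^{r'}}\le\av{|\hat\sigma-\sigma|^{r'}}$ a.e. In particular, \eqref{OSC} holds.
\end{Lemma}

\section{Relative energy}\label{RE}

In this section we assume (A) and prove \eqref{STAR} for the limit from Section \ref{OP}. By Lemma \ref{EL1} and \eqref{C2}, the limit of \eqref{E6} is
\begin{equation}\label{R1}
\partial_tE+\Div\big((E+\bar p)\vu-\bS\vu\big)+\av{\hat\bS:\bD\hat\vu}\le\Div\mathfrak F,\qquad E=\tfrac12\vr|\vu|^2+\av P,
\end{equation}
where $\mathfrak F$ is a vector measure with $|\mathfrak F|\le\ff$. We now write $e=1+\bar p+\vr|\vu|^2$, so that \eqref{E7} still holds. Define $N\in L^r(0,T)$ by
\[
N^r=1+\|\vu\|_{W^{1,r}}^r+\int_\Omega\av{|\nabla\hat\vu|^r}+\|\bS\|_{r'}^{r'}+\|e\|_{m'}^{r'}.
\]

The parameter $\lambda$ runs through the powers of $2$. We set
\[
\Lambda=\lambda^{r-1},\qquad P_\lambda=T_\Lambda(P),\qquad p_\lambda(\vr)=\vr P_\lambda'(\vr)-P_\lambda(\vr).
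\]
Then $p_\lambda$ is a Lipschitz function of $p$, uniformly in $\lambda$, and
\begin{equation}\label{R2}
|p_\lambda|\lesssim P_\lambda\approx\min\{p,\Lambda\},\qquad |p-p_\lambda|\lesssim(P-P_\lambda)+\Lambda1_{P>\Lambda}.
\end{equation}

We call $t_0$ \emph{regular} if all of the following hold:
\begin{itemize}
\item $\ff_{t_0}$ exists, and $\ff$ has no mass at time $t_0$;
\item $t_0$ is a Lebesgue point of $N^r$, and of $\vu:(0,T)\to W^{1,r}$ in the $r$-th power mean;
\item $t_0$ is a Lebesgue point of the countably many $L^1(\Omega)$-valued functions used below, namely $E$, $\vr$, $\vr\vu$, $\cC$, $\cD$, and the means and covariances indexed by $\lambda$.
\end{itemize}
Almost every time is regular, and our balance laws can be integrated starting from such a time. Below, $I=(t_0,t_0+\tau)$ with $\tau$ small. Constants may depend on $t_0$ and on the spatial cut-off functions, but not on $\lambda$ or $\tau$. In particular, $\int_IN^r+\ff(I\times\Ov\Omega)\lesssim\tau$.

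\subsection{Short time estimates}

Let $\vU=\vu(t_0)$. The Lipschitz truncation \cite[Section 6.6]{EG} provides functions $\vw=\vw_L$, $L\ge1$, such that
\begin{equation}\label{R3}
\|\vw\|_{W^{1,\infty}}\lesssim L,\qquad |\{\vw\ne\vU\}|=o(L^{-r}),\qquad \vw\to\vU\ \mbox{in}\ W^{1,r}\quad\mbox{as}\ L\to\infty.
\end{equation}
The condition $\kappa<\kappa_0$ means $2\gamma'r'<m$. Hence $|\vw|^{2\gamma'}$ and $|\vU|^{2\gamma'}$ are bounded in $L^{r'}(\Omega)$.

Our relative energy is
\[
\E=\tfrac12\vr|\vu-\vw|^2+\av{P-P_\lambda}\ge0.
\]
It contains only the part of the internal energy above the level $\Lambda$. By Young's inequality and $p(\vr)\le\bar p$,
\begin{equation}\label{R4}
\bar p\lesssim\av{P_\lambda}+\E,\qquad \vr|\vw|^2\lesssim\bar p+|\vw|^{2\gamma'},\qquad \|\E\|_{m'}\lesssim N^{r-1}.
\end{equation}
As in \cite[Section 5]{AFN}, we combine \eqref{R1}, equation \eqref{E9} multiplied by $\vw$, the equation of continuity multiplied by $\frac12|\vw|^2$, and \eqref{C3} with $b=P_\lambda$. The result is
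\begin{multline}\label{R5}
\partial_t\E+\Div\big(\E\vu+(\bar p\,\bI-\bS)(\vu-\vw)-\mathfrak F\big)+\av{\hat\bS:\bD\hat\vu}-\bS:\nabla\vw\\
\le\av{p_\lambda\Div\hat\vu}-\bar p\Div\vw-\vr(\vu\cdot\nabla\vw)\cdot(\vu-\vw).
\end{multline}

Let $\varphi\in C_c^\infty(\Omega)$, $0\le\varphi\le1$, and $K={\rm supp}\,\varphi$. Suppose that for some $Y\ge1$,
\begin{equation}\label{R6}
\int_K\av{P_\lambda^{r'}}(t_0)\lesssim Y,\qquad \lambda\tau\le Y^{1/r},\qquad L\tau\le1,\qquad |\{\vw\ne\vU\}|\lesssim\tau^r.
\end{equation}

Put $X(t)=\int\varphi\av{P_\lambda^{r'}}$. The function $b=P_\lambda^{r'}$ satisfies $b+\vr|b'|\lesssim\lambda P_\lambda$. So \eqref{C3} gives, for $t\in I$,
\[
|X(t)-X(t_0)|\lesssim\lambda\int_I(X^{1/r'}N+N^r)\lesssim Y^{1/r}\Big(1+\sup_IX^{1/r'}\Big).
\]
Hence $X\lesssim Y$ on $I$.

At time $t_0$, H\"older's inequality on the set $\{\vw\ne\vU\}$ gives
\begin{equation}\label{R7}
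\int\varphi\vr|\vU-\vw|^2\lesssim\int_{K\cap\{\vw\ne\vU\}}\big(\bar p+|\vU-\vw|^{2\gamma'}\big)\lesssim\int_K\av{P-P_\lambda}+Y^{1/r'}|\{\vw\ne\vU\}|^{1/r}.
\end{equation}
Now test \eqref{R5} with $\varphi$ and drop $\av{\hat\bS:\bD\hat\vu}\ge0$. The flux terms other than $\mathfrak F$, and the term $\bS:\nabla\vw$, contribute $O(N^r)$. For $0<\eta\le1$,
\begin{equation}\label{R8}
|\vr(\vu\cdot\nabla\vw)\cdot(\vu-\vw)|\lesssim\eta^{-1}L\E+\eta\,\vr|\vw|^2|\nabla\vw|.
\end{equation}
By \eqref{R2}, \eqref{R4} and \eqref{R8} with $\eta=1$, the right-hand side of \eqref{R5} contributes $O(L\int\varphi\E+Y^{1/r'}N)$. As $L\tau\le1$, Gronwall's lemma yields the following.

\begin{Lemma}[{\bf Short time stability}]\label{RL1}
Let $t_0$ be regular and assume \eqref{R6}. Then, for a.a.\ $t\in I$,
\[
\int_\Omega\varphi\av{P_\lambda^{r'}}(t)\lesssim Y,\qquad \int_\Omega\varphi\E(t)\lesssim\int_K\av{P-P_\lambda}(t_0)+\tau Y^{1/r'}.
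\]
\end{Lemma}

\subsection{The pressure at a typical time}

\begin{Proposition}[{\bf Pressure at a fixed time}]\label{RP1}
For a.a.\ $t_0$ we have $\av{\hat p^{r'}}(t_0)\in L^1_{\rm loc}(\Omega)$.
\end{Proposition}

\begin{proof}
For $\alpha\in(0,1)$ consider the statement
\[
({\rm I}_\alpha)\qquad\mbox{for a.a.}\ t_0\ \mbox{and every compact}\ K\subset\Omega,\qquad\int_K\av{1_{\hat p>\Lambda}}(t_0)\lesssim\lambda^{\alpha-r}.
\]
As $\av{\hat p^{1+\kappa}}\in L^1(Q)$, it holds for $\alpha=1-r/m$. We assume $({\rm I}_\alpha)$ and improve it by an amount independent of $\alpha$. Let $\epsilon_0=\frac13(r-1)(\kappa_0-\kappa)$, and define
\[
V=\lambda^{\alpha-r},\qquad \tau=\lambda^{-\epsilon_0}V^{1/r},\qquad L=1/\tau,\qquad \ell=(\lambda^{\epsilon_0}V)^{1/d}.
\]
Then $V,\tau,\ell\to0$ as $\lambda\to\infty$, and $\lambda\Lambda V=\lambda^\alpha$. Fix $\varphi$ as above, and a compact neighbourhood $K'\subset\Omega$ of its support. We take $\lambda$ large.

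{\bf Step 1: Bounds on $I$.} Summing $({\rm I}_\alpha)$ over dyadic levels gives
\[
\int_K\av{P_\lambda^{r'}+\lambda(P-P_\lambda)}(t_0)\lesssim\lambda^\alpha
\]
for every compact $K$. Apply Lemma \ref{RL1} with $Y=\lambda^\alpha$ and a cut-off function equal to one on $K'$. By \eqref{R4} we have $e\lesssim e_1+\E$, where $e_1=1+\av{P_\lambda}+|\vw|^{2\gamma'}$. For a.a.\ $t\in I$,
\begin{equation}\label{R9}
\|e_1\|_{L^{r'}(K')}\lesssim\Lambda V^{1/r'},\qquad \|\E\|_{L^1(K')}\lesssim\Lambda V,\qquad \int_{K'}\av{1_{\hat p>\Lambda}}\lesssim V.
\end{equation}
Define $q_1,q_2\in(1,m)$ by $\frac1{q_1}=\frac1r+\frac{\kappa_0}{r'}$ and $\frac1{q_2}=\kappa_0$. By \eqref{E7} and \eqref{R9},
\begin{equation}\label{R10}
\int_{K'}\vr|\vu||\Psi|\lesssim A\Lambda^{1-\kappa_0}V\qquad\mbox{whenever}\quad\|\Psi\|_{q_i}\le AV^{1/q_i},\ i=1,2.
\end{equation}

{\bf Step 2: The volume of the high pressure set varies slowly.} Let $b=\Theta(p/\Lambda)$, where $\Theta$ is smooth and non-decreasing, $\Theta=0$ on $[0,1]$, and $\Theta=1$ on $[2,\infty)$. By \eqref{C3}, $f=\varphi\av b$ solves
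\[
\partial_tf+\Div(f\vu)=g,\qquad g=\varphi\av{(b-\hat\vr b')\Div\hat\vu}+\av b\vu\cdot\nabla\varphi.
\]
By \eqref{R9} and H\"older's inequality,
\[
\|f\|_q\lesssim V^{1/q}\quad(1\le q\le\infty),\qquad \|g\|_q\lesssim NV^{1/q-1/r}\quad(1\le q\le r).
\]
Thus $x_\lambda(t)=\lambda^r\int f(t)$ satisfies, for $t\in I$,
\begin{equation}\label{R11}
|x_\lambda(t)-x_\lambda(t_0)|\lesssim\lambda^r\tau V^{1/r'}=\lambda^{\alpha-\epsilon_0}.
\end{equation}

{\bf Step 3: Testing the momentum equation.} Let $\vartheta_\ell$ be a radial mollifier supported in the ball $B_\ell$. Let $\vG_\ell=\nabla\Delta^{-1}(\delta_0-\vartheta_\ell)$, where $\delta_0$ is the Dirac mass. This kernel is supported in $\Ov{B_\ell}$ and satisfies $|\vG_\ell(x)|\lesssim|x|^{1-d}$. Convolution with $\nabla\vG_\ell$ is bounded on $L^q$, $1<q<\infty$, uniformly in $\ell$.

Choose $0\le\omega\in C_c^\infty(I)$ with $\int\omega=1$ and $\omega+\tau|\omega'|\lesssim1/\tau$. Test \eqref{E9} with $\bfpsi=\omega\,\vG_\ell*f$. This is justified by mollification and Lemma \ref{EL1}. We get
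\begin{equation}\label{R12}
\lambda\int_Q\omega(\bar p-\sigma+\vartheta_\ell*\sigma)f=\lambda\int_Q\omega\,\bar p\,(\vartheta_\ell*f)-\lambda\int_Q\vr\vu\cdot(\partial_t+\vu\cdot\nabla)\bfpsi.
\end{equation}

We have $\|\vartheta_\ell*f\|_\infty\lesssim V\ell^{-d}=\lambda^{-\epsilon_0}$, and so $\|\vartheta_\ell*f\|_r\lesssim\lambda^{-\epsilon_0/r'}V^{1/r}$. By \eqref{R9}, the first term on the right of \eqref{R12} is $O(\lambda^{\alpha-\epsilon_0/r'})$.

For the second term, write
\[
(\partial_t+\vu\cdot\nabla)\bfpsi=\omega'\,\vG_\ell*f+\omega\Big(\vu\cdot\nabla\vG_\ell*f-\sum_j\partial_j\vG_\ell*(fu_j)+\vG_\ell*g\Big).
\]
Let $q\in\{q_1,q_2\}$. The two singular integrals are $O(NV^{1/q-1/m})$ in $L^q$. We estimate the other two terms by Young's inequality. If $q>r$ we use $\|\vG_\ell*g\|_q\lesssim\ell^{1-d(1/r-1/q)}\|g\|_r$, which holds since $\frac1r-\frac1q<\frac1d$. In all cases,
\[
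\tau^{-1}\|\vG_\ell*f\|_q+\|\vG_\ell*g\|_q\lesssim\lambda^{2\epsilon_0}NV^{\frac1q+\frac1d-\frac1r}\le\lambda^{2\epsilon_0}NV^{\frac1q-\frac1m}.
\]
Now $V^{-1/m}\le\lambda^{r/m}=\Lambda^\kappa$. By \eqref{R10}, the second term on the right of \eqref{R12} is at most a constant times
\[
\lambda^{1+2\epsilon_0}V^{-1/m}\Lambda^{1-\kappa_0}V\le\lambda^{\alpha+2\epsilon_0}\Lambda^{\kappa-\kappa_0}=\lambda^{\alpha-\epsilon_0}.
\]

For the left-hand side, let $\Xi=|\hat p-\bar p|+2M\sigma$, where $M$ is the spatial maximal operator. By Lemma \ref{EL2} and the maximal theorem, $\av{\Xi^{r'}}\in L^1(Q)$. Since $\hat p\ge\Lambda$ wherever $b\ne0$,
\[
(\bar p-\sigma+\vartheta_\ell*\sigma)\av b\ge\av{(\Lambda-\Xi)b}\ge\tfrac12\Lambda\av b-\av{\Xi\,1_{\Xi>\Lambda/2}}.
\]
Set $h_\lambda(t)=\lambda\int_\Omega\av{\Xi\,1_{\Xi>\Lambda/2}}$. Then $\sum_\lambda h_\lambda\lesssim\int_\Omega\av{\Xi^{r'}}\in L^1(0,T)$. From \eqref{R11} and \eqref{R12} we conclude that
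\begin{equation}\label{R13}
x_\lambda(t_0)\lesssim\frac1\tau\int_{t_0}^{t_0+\tau}h_\lambda\D t+\lambda^{\alpha-\epsilon_0/r'}.
\end{equation}

{\bf Step 4: Iteration.} The length $\tau$ depends on $\lambda$ but not on $t_0$. By Fubini's theorem, the first term on the right of \eqref{R13} is summable in $\lambda$ for a.a.\ $t_0$. Also, $x_\lambda\ge\lambda^r\int\varphi\av{1_{\hat p>2\Lambda}}$. So $({\rm I}_\alpha)$ implies $({\rm I}_{\alpha'})$ for every $\alpha'\in(0,1)$ with $\alpha'\ge\alpha-\epsilon_0/r'$.

After finitely many steps we reach some $\alpha\in(0,\epsilon_0/r')$. Then \eqref{R13} gives $\sum_\lambda x_\lambda(t_0)<\infty$. This is the assertion, because $\Lambda^{r'}=\lambda^r$.
\end{proof}

\subsection{The covariance inequality}

Let $t_0$ be a regular time at which Proposition \ref{RP1} holds, and let $\varphi$, $K'$ be as above. On any compact set $K$,
\[
\lambda\int_K\av{P-P_\lambda}(t_0)\lesssim\int_K\av{\hat p^{r'}1_{P>\Lambda}}(t_0)\to0\quad\mbox{as}\ \lambda\to\infty.
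\]
Using also \eqref{R3}, we can choose $\tau=\tau(\lambda)$ and then $L=L(\lambda)\to\infty$ so that
\[
\lambda\tau\to0,\qquad L\tau\to0,\qquad \int_K\av{P-P_\lambda}(t_0)=o(\tau),\qquad |\{\vw\ne\vU\}|=o(\tau^r),
\]
where $K\subset\Omega$ is a compact neighbourhood of $K'$. By \eqref{R7} and Lemma \ref{RL1} with $Y=1$,
\begin{equation}\label{R14}
\int\varphi\E(t_0)=o(\tau),\qquad \int_{K'}\E(t)\lesssim\tau,\qquad \int_{K'}\av{P_\lambda^{r'}}(t)\lesssim1\quad\mbox{for a.a.}\ t\in I.
\end{equation}
We test \eqref{R5} with $\varphi$, integrate over $I$, divide by $\tau$, and let $\lambda\to\infty$. The average of $\|\vu-\vw\|_{W^{1,r}}^r$ over $I$ tends to zero. The individual terms behave as follows.

\begin{itemize}
\item {\bf Time derivative.} Its lower limit is non-negative, by \eqref{R14} and $\E\ge0$.

\item {\bf Fluxes.} The averages of $\int(\bar p+|\bS|)|\vu-\vw|$ and $\int\E|\vu-\vU|$ tend to zero by H\"older's inequality. So does the average of $\int_{K'}\E|\vU|$: approximate $\vU$ in $L^m$ by bounded functions and use \eqref{R4}, \eqref{R14}. The contribution of $\mathfrak F$ is at most $\int|\nabla\varphi|\D\ff_{t_0}$ in the limit.

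\item {\bf Convective term.} By \eqref{R4}, \eqref{R8} and \eqref{R14}, it is $O(\eta^{-1}L\tau+\eta)$ for every $\eta\in(0,1]$. So it tends to zero.

\item {\bf Viscous terms.} They equal $\cD+\bS:\nabla(\vu-\vw)$, and contribute $\int\varphi\cD(t_0)$.

\item {\bf Pressure terms.} They equal
\[
\cov(p_\lambda,\Div\hat\vu)+\av{p_\lambda}\Div(\vu-\vw)-\av{\hat p-p_\lambda}\Div\vw.
\]
By \eqref{OSC}, the functions $\sup_{\lambda\ge\lambda_0}|\cov(p_\lambda,\Div\hat\vu)-\cC|$ are integrable and decrease to zero as $\lambda_0\to\infty$. So, for a.a.\ $t_0$, the first term contributes $\int\varphi\,\cC(t_0)$. The second tends to zero by \eqref{R14}. By \eqref{R2} and \eqref{R14}, the integral of the third is at most a constant times
\[
L\tau+\Big(\int_{K'}\av{1_{P>\Lambda}}|\nabla\vw|^r\Big)^{1/r}.
\]
This tends to zero uniformly on $I$, as $\int_{K'}\av{1_{P>\Lambda}}\lesssim\lambda^{-r}$ and $|\nabla\vw|^r$ converges in $L^1$.
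\end{itemize}

The exceptional set of times does not depend on $\varphi$. We have proved the following.

\begin{Proposition}[{\bf Covariance inequality}]\label{RP2}
In case {\rm (A)}, inequality \eqref{STAR} holds with $\cD_0=0$.
\end{Proposition}

\section{Existence}

We complete the limit $\delta\to0$. In case (A), Lemma \ref{EL2} and Propositions \ref{RP2} and \ref{CP2} give $\vr_n\to\vr$ in $L^\gamma(Q)$, together with \eqref{P3}.

In case (B), $\bS_n=\mathbb A\bD\vu_n$ with a constant symmetric tensor $\mathbb A$, so \eqref{P3} passes to the limit. It remains to prove $\cC\ge0$. Write $\mathcal N=-\Div(\mathbb A\bD\,\cdot)$. The traceless part of the symmetric product of vectors ${\bf a}$ and $\xi$ has squared norm at least $\frac12|{\bf a}|^2|\xi|^2$. Hence the symbol $\mathcal N(\xi)$ is positive definite for $\xi\ne0$, by \eqref{S1}.

Take $\cA=-\mathcal N^{-1}\nabla$ and $b=b_k=p(T_k(\vr))$ in \eqref{E10}. The operator $\mathcal M=\Div\cA$ has the non-negative symbol $\xi\cdot\mathcal N(\xi)^{-1}\xi$, which is homogeneous of degree zero. Moreover,
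\[
\int\mathbb A\bD(\chi\vu_n):\nabla\cA f_n=\int f_n\Div(\chi\vu_n).
\]
The terms with $\nabla\chi$ tend to zero by Lemma \ref{AL}, and $\mathcal Mf_n\rightharpoonup0$. Therefore
\[
\int_Q\chi^2\cov(b_k,\Div\hat\vu)=\lim_{n\to\infty}\int_Q\chi\,(p(\vr_n)-\bar p)\,\mathcal Mf_n.
\]
Split $p=b_k+(b_l-b_k)+(p-b_l)$ with $l>k$, and split $\bar p$ accordingly.
\begin{itemize}
\item The first part gives $\int f_n\mathcal Mf_n\ge0$.
\item The second gives, in the limit, at most $C\|\var(b_l-b_k)\|_{L^1(Q)}^{1/2}\|\var b_k\|_{L^1(Q)}^{1/2}$ in absolute value.
\item The third tends to zero as $l\to\infty$, uniformly in $n$, by Lemma \ref{EL1}.
\end{itemize}
All these variances are dominated by $C\var\hat p$, which is integrable by Lemma \ref{EL2}. Letting $l\to\infty$ and then $k\to\infty$, we obtain $\int_Q\chi^2\cC\ge0$. Proposition \ref{CP1} now gives $\vr_n\to\vr$ in $L^\gamma(Q)$.

In both cases $\bar p=p(\vr)$. Equation \eqref{C3} with $b(\vr)=\vr$ gives \eqref{W1}, where $\vr^\partial$ is the barycentre of $\nu$. Equation \eqref{E9} gives \eqref{W2}, since its fluxes belong to $L^{1+}$. Finally, we pass to the limit in \eqref{E2}. The right-hand side converges by Lemma \ref{EL1}. On the left we use lower semicontinuity, \eqref{C4}, and $P(\vr^\partial)\le\nu[P]$ on $\Gamma_{\rm out}$. This gives \eqref{W3} and completes the proof of the main result.

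\begin{Theorem}[{\bf Global existence of weak solutions}]\label{MT}
Let $\Omega\subset R^d$, $d=2,3$, be a bounded Lipschitz domain, and let $T>0$. Let $p(\vr)=a\vr^\gamma$, $a>0$, and let $F\ge0$ be convex with $F(0)=0$ and \eqref{S1}. Suppose that either
\[
r>\frac{3d}{d+2}\quad\mbox{and}\quad\gamma>\max\Big\{1,\frac{d(r-1)}{(d+2)r-3d}\Big\},
\]
or $F$ is a quadratic form and $\gamma>d/2$.

Then, for all data satisfying \eqref{S2}, problem \eqref{P1}--\eqref{P4} has a weak solution in the sense of Definition \ref{WD}. Moreover, $\partial_tb(\vr)+\Div(b(\vr)\vu)+(\vr b'(\vr)-b(\vr))\Div\vu=0$ in $\mathcal D'(Q)$ for every admissible $b$.
\end{Theorem}

\section{Concluding remarks}\label{CR}

The solutions of Theorem \ref{MT} are dissipative solutions in the sense of \cite{AFN} whose Reynolds stress and energy defect vanish. If $F$ also satisfies the strict convexity hypothesis of that paper, they obey its weak--strong uniqueness principle \cite[Theorem 6.3]{AFN}. Our structural assumptions are narrower than those of \cite{AFN} in two respects: we use the upper bound in \eqref{S1}, and the pressure is an exact power.

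For $r\ge d$, every $\gamma>1$ is covered. This includes Bingham fluids with positive viscosity in the plane. For $r<d$ and non-linear $F$, the conditions read
\[
d=2:\quad r>\frac32,\ \ \gamma>\frac{r-1}{2r-3};\qquad\qquad d=3:\quad r>\frac95,\ \ \gamma>\frac{3(r-1)}{5r-9}.
\]

The natural conjecture is that weak solutions exist whenever the energy bounds make the convective term compact, that is, for $r,\gamma>1$ with
\[
\frac1\gamma+\frac2r<1+\frac2d.
\]
Theorem \ref{MT} proves this for $r\ge d$ and for quadratic $F$. We neither prove nor disprove it in the remaining cases, such as a non-linear law with $r=2$, $d=3$ and $\frac32<\gamma\le3$. The restriction $\kappa<\kappa_0$ with $\kappa=r'/m$ is needed both for the equi-integrability of the energy flux in Lemma \ref{EL1} and for the gain $\epsilon_0>0$ in Proposition \ref{RP1}.

\section{Appendix}

The following is a variant of \cite[Lemma 5.1]{Lions} and \cite[Lemma 8.1]{AFN}.

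\begin{Lemma}\label{AL}
Let $q>1$. Suppose that $f_n\to f$ in $\Cw([0,T];L^q(\Omega))$, that $g_n\rightharpoonup g$ in $L^q(0,T;W^{1,q}(\Omega))$, and that $f_ng_n$ is equi-integrable. Then $f_ng_n\rightharpoonup fg$ in $L^1(Q)$.
\end{Lemma}

\begin{proof}
Suppose first that $g_n$ is uniformly bounded, and let $\varphi\in C_c^\infty(Q)$. By interpolation, $g_n-\vartheta_\ell*g_n\to0$ in $L^{q'}({\rm supp}\,\varphi)$ as $\ell\to0$, uniformly in $n$. For fixed $\ell$,
\[
\int_Q\varphi f_n(\vartheta_\ell*g_n)=\int_Q\big(\vartheta_\ell*(\varphi f_n)\big)g_n,
\]
and $\vartheta_\ell*(\varphi f_n)$ converges uniformly. The claim follows in this case.

In general, let $g_n^k$ be $g_n$ truncated at the levels $\pm k$, and let $g^k$ be its weak limit along a subsequence. Then $f_ng_n^k\rightharpoonup fg^k$. By equi-integrability, $g_n-g_n^k$ and $f_n(g_n-g_n^k)$ tend to zero in $L^1(Q)$ as $k\to\infty$, uniformly in $n$. Thus $g^k\to g$ in $L^1(Q)$, and $fg^k$ converges in $L^1(Q)$ to any weak limit of $f_ng_n$. This limit is therefore $fg$.
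\end{proof}

\end{document}
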